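\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\rr}{\mathsf r}
\newcommand{\M}{\mathfrak M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cV}{\mathcal V}
\newcommand{\cJ}{\mathcal J}
\newcommand{\td}{\tilde\partial}
\newcommand{\by}{\mathbf y}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
\title[Blow-up for thermal non-equilibrium flows]{Finite-Time Blow-up of Small Smooth Solutions for Thermal Non-equilibrium Flows in Three Space Dimensions}
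\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract.} The three-dimensional equations of a gas in vibrational non-equilibrium are considered near a constant equilibrium state, without the irrotationality condition. We show that small data global existence fails in every Sobolev space $H^s$, $s\ge3$. There are smooth, compactly supported perturbations, arbitrarily small in $H^s\cap L^1$, whose solutions break down in finite time, and the breakdown persists on an open set of data. The proof constructs a thin shear layer inside a weak vortex, excites its Kelvin--Helmholtz instability, and shows by a weighted functional that relaxation cannot absorb the emitted sound.

\section{Introduction}
This paper concerns the Cauchy problem for a gas with one internal mode out of equilibrium \cite{vk,z3}:
\begin{equation}\label{sys}
\left\{\begin{aligned}
&\partial_t\rho+\dv(\rho u)=0,\qquad x\in\R^3,\\
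&\partial_t(\rho u)+\dv(\rho u\otimes u)+\nabla p=0,\\
&\partial_t(\rho\mathcal E)+\dv(\rho\mathcal Eu+pu)=0,\\
&\partial_t(\rho q)+\dv(\rho qu)=\nu\rho(Q-q).
\end{aligned}\right.
\end{equation}
Here $\rho,u,p$ are the density, velocity and pressure, $q$ is the vibrational energy, $Q$ is its local equilibrium value, and $\nu>0$ is the inverse of the relaxation time. As in \cite{hl,dy}, the state equations are
\[
\mathcal E=e_1+q+\frac{|u|^2}2,\qquad e_1=\frac{\alpha p}{2\rho},\qquad Q=\frac{\alpha_fp}{2\rho},\qquad \alpha,\alpha_f>0 .
\]
Write $V=(\rho,u,e_1,q)$ and fix an equilibrium $\bar V=(\bar\rho,0,\bar e_1,\bar q)$ with $\bar\rho,\bar e_1>0$ and $\bar q=\alpha_f\bar e_1/\alpha$. Let $T_*(V_0)$ be the lifespan of the maximal solution with data $V_0$ in the class $V-\bar V\in C([0,T_*);H^3)$, $\rho,e_1,q>0$. Higher regularity persists up to $T_*$. If $T_*<\infty$, then $\nabla V$ becomes unbounded or $V$ leaves every compact subset of the state space \cite{kato,majda}.

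For balance laws with a dissipative entropy, the Shizuta--Kawashima condition \cite{sk} gives global small solutions \cite{hn,y}. System \eqref{sys} violates it. In one dimension only the entropy is undamped, and Zeng \cite{z2} proved global existence nevertheless; see \cite{qw} for a general theory. In three dimensions her Green's function \cite{z3} shows that the solenoidal part of the velocity is undamped as well. Huang and Luo \cite{hl} obtained global solutions in $H^3\cap L^1$ for irrotational flows, and Deng and Yang \cite{dy} described the pointwise structure of such flows. Irrotationality is a severe restriction, since the baroclinic term $\nabla\rho\times\nabla p$ does not preserve it in general. The basic question left by these works is whether all small smooth solutions of \eqref{sys} are global.

Without relaxation, small solutions form singularities \cite{sid,kwyy,w}. These results rely on the steepening of the sound wave emitted by the data. In \eqref{sys} short sound waves are damped at a fixed exponential rate, which suppresses this mechanism. The recent blow-up constructions for the incompressible Euler equations \cite{oa,zheng,abc} suggest that vorticity may be an obstruction, but they do not apply to \eqref{sys}, and we do not use them.

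Our main result answers the question in the negative.

\begin{Theorem}[\textbf{Blow-up of small solutions}]\label{main1}
Let $\nu=1$. For every integer $s\ge3$ and every $\epsilon>0$ there are data $V_0$ with
\[
V_0-\bar V\in C_c^\infty(\R^3),\qquad \|V_0-\bar V\|_{H^s}+\|V_0-\bar V\|_{L^1}\le\epsilon,\qquad T_*(V_0)<\infty .
\]
Moreover, $T_*(V_0')<\infty$ for all $V_0'$ in an $H^3$-neighborhood of $V_0$.
\end{Theorem}

\begin{Theorem}[\textbf{Lifespan}]\label{main2}
Let $\nu=1$ and $s\ge3$. For all small $\epsilon>0$ there are data with $V_0-\bar V\in C_c^\infty(\R^3)$, $\|V_0-\bar V\|_{H^s}\le\epsilon$ and $T_*(V_0)\le C\epsilon^{-2}\log^2(1/\epsilon)$.
\end{Theorem}

\begin{Remark}
Any other fixed $\nu>0$ reduces to $\nu=1$ by scaling. Thus the irrotationality condition in \cite{hl} cannot be removed, whatever Sobolev regularity is assumed. Since blow-up occurs on open sets, global existence does not hold for generic small data either.
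\end{Remark}

\begin{Remark}
Our data carry vorticity, and they are not small in the weighted norms of \cite[Theorem 1.1]{dy}. The last step of the proof is by contradiction. It points to shock formation, but it does not identify the singularity.
\end{Remark}

The proof has three stages. A weak columnar vortex of size $\delta$ is centrifugally unstable. In time $T\sim\delta^{-1}\log(1/\delta)$ it amplifies a smooth seed into a shear layer whose amplitude $a$ is much larger than its thickness $1/k$. Finite propagation speed allows the column to be cut at length $O(T)$, so that its $H^s$ norm is $O(\delta T^{1/2})=o(1)$. Next, the layer develops Kelvin--Helmholtz waves, which grow at the rate $ak\gg1$. Finally, these waves emit sound which is too steep to be damped.

Several ingredients have predecessors. Strong oscillations along a linearly degenerate field and their instability were studied by Cheverry, Gu\`es and M\'etivier \cite{cgm}. Expansions in powers of a growing exponential were used by Grenier \cite{g} and by Grenier and Nguyen \cite{gn}. The use of one amplified layer to drive the next instability is central in \cite{cm,oa,abc}. The generation of sound by Reynolds stresses is Lighthill's mechanism \cite{l}. The final functional descends from that of Sideris \cite{sid}, with an exponential test function as in \cite{yz,lxz}.

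The paper is organized as follows. Section 2 contains the reformulation, the parameters and three computational lemmas, which are proved in the Appendix. Section 3 constructs the layer, Section 4 its instability, and Section 5 completes the proofs.

{\bf Notations.} We write $x=(x_h,z)$, $r=|x_h|$, $x_h^\perp=(-x_2,x_1)$ and $D_h=-i\nabla_h$. A field is \emph{axisymmetric} if its cylindrical components do not depend on the angle; swirl is allowed. Subscripts denote components. In particular $w_r,w_\theta,w_3$ are the velocity components of $w$.

\section{Preliminaries: Reformulation, Vortex and Computational Lemmas}

\subsection{Reformulation and Energy Estimates}
From now on $0<\nu\le1$, and all estimates are uniform in $\nu$. Choose units with $\bar\rho=\bar p=1$ and put
\[
\gamma=1+\frac2\alpha,\quad c=\sqrt\gamma,\quad b=\frac{\alpha_f}\alpha,\qquad
\sigma=\log p,\quad\Theta=\frac p\rho-1,\quad\vartheta=\frac{Q-q}{e_1}<b .
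\]
With $D_t=\partial_t+u\cdot\nabla$, system \eqref{sys} becomes exactly quadratic:
\begin{align*}
&D_t\sigma+\gamma\dv u+\nu\vartheta=0,&&D_t\Theta+(1+\Theta)\bigl((\gamma-1)\dv u+\nu\vartheta\bigr)=0,\\
&D_tu+(1+\Theta)\nabla\sigma=0,&&D_t\vartheta+(b-\vartheta)\bigl((\gamma-1)\dv u+\nu\vartheta\bigr)+\nu\vartheta=0.
\end{align*}
In particular,
\begin{equation}\label{ent}
D_t\log(p\rho^{-\gamma})=-\nu\vartheta\ge-b .
\end{equation}
Set $y_1=\vartheta-b(\gamma-1)\sigma/\gamma$, $y_2=\Theta-(\gamma-1)\sigma/\gamma-y_1/(\gamma+b)$ and $W=(\sigma,u,y)$. Then
\begin{equation}\label{P}
\mathcal P(W):=\partial_tW+\cA W+\nu\cR W+N(W,W)=0,
\end{equation}
where $\cA W=(\gamma\dv u,\nabla\sigma,0)$, $\cR W=(\vartheta,0,(1+b/\gamma)\vartheta,0)$ and
\[
N(W,W')=u\cdot\nabla W'+(0,\Theta\nabla\sigma',N_y).
\]
The components of $N_y$ are linear combinations of $\Theta\dv u'$, $\vartheta\dv u'$, $\nu\Theta\vartheta'$ and $\nu\vartheta\vartheta'$. We use the inner product with
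\[
|W|^2=\frac{\sigma^2}\gamma+|u|^2+\frac{\gamma y_1^2}{b(\gamma-1)(\gamma+b)}+y_2^2 .
\]
Then $\cA$ is skew-adjoint and $\langle\cR W,W\rangle=\vartheta^2/(b(\gamma-1))\ge0$.

Two linear combinations of $\log(p\rho^{-\gamma})$ and $\log(q/\bar q)$ equal $y+O(|W|^2)$, and their material derivatives contain no derivative of $W$. Using them as unknowns, one obtains a symmetrizer $S=S(\Theta,\vartheta)$ of \eqref{P} with $S(0)=I$. Its velocity block is $(1+\Theta)^{-1}I$, it does not couple the velocity to the scalars, and the flux of $\langle Sv,v\rangle$ is
\begin{equation}\label{flux}
u\langle Sv,v\rangle+2v_\sigma v_u .
\end{equation}
We use the standard theory of symmetric hyperbolic systems \cite{kato,majda}: local existence, continuous dependence in $H^3$, and continuation under $W^{1,\infty}$ bounds. We also use local uniqueness: two $C^1$ solutions which agree on the base of a lens-shaped region agree throughout it, if its lateral boundary recedes at least at the characteristic speeds of \emph{one} of them.

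\subsection{The Columnar Vortex and the Parameters}
For small $\delta>0$, let $W^c$ be the steady solution
\[
u^c=\Omega x_h^\perp,\qquad\Omega=\delta e^{-r^4},\qquad\sigma^c=-\int_r^\infty r'\Omega^2\,dr',\qquad\Theta^c=\vartheta^c=0 .
\]
On axisymmetric fields $u^c\cdot\nabla$ acts as a matrix. For axisymmetric $w$ one therefore has
\[
\mathcal P(W^c+w)=L_0w+N(w,w),\qquad L_0=\partial_t+\cA+\nu\cR+B(x_h).
\]
In polar components the horizontal velocity block of $B$ is $-\mathbf N(r)$, where
\[
\mathbf N(r)=\Omega\begin{pmatrix}0&2\\4r^4-2&0\end{pmatrix}.
\]
All other entries of $B$ are $O(\delta^2)$. Hence
\begin{equation}\label{B}
\re\langle Bw,w\rangle\ge-(2r^4\Omega+C\delta^2)|w|^2,\qquad\int e^{2|\xi|}|\hat B(\xi)|\,d\xi\le C\delta .
\end{equation}
The strain $2r^4\Omega$ has its maximum $\lambda=2\delta/e$ at $r=1$. The profile $\Omega$ was chosen so that $\lambda$ is also an eigenvalue of $\mathbf N(1)$, with eigenvector $(1,1)$. Thus the plain energy estimate is sharp.

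Fix $s\ge3$, then a large number $\Lambda$, then a large number $A$, and set
\begin{gather*}
a=\delta^A,\qquad k=a^{-2000},\qquad\lambda_1=\lambda+\delta^{3/2},\qquad T=(s+10)\lambda^{-1}\log k,\\
h=ak,\qquad n=h/\lambda,\qquad H(t)=ne^{\lambda t},\qquad n_1=a^{1/2}k,\\
t_0=-\Lambda/\lambda,\qquad t_1=t_0+1/\lambda .
\end{gather*}
All statements are for sufficiently small $\delta$, and $o(1)$ refers to $\delta\to0$. Constants $C$ may depend on $s,\Lambda,A$, while constants $C_s$ do not depend on $\Lambda,A$. Exponents in $\delta^{-C}$ do not depend on $A$, so that $a^{1/4}\delta^{-C}=o(1)$. Note that $\delta T=O(\log(1/\delta))$.

Put $X=k(r-1)$, $Z=kz$, $\td^I=k^{-|I|}\partial_x^I$ and
\[
|g|_j=\sum_{|I|\le j}\|\td^Ig\|_{L^\infty},\qquad\|g\|_j^2=k^2\sum_{|I|\le j}\|\td^Ig\|_{L^2}^2 .
\]
For axisymmetric $g$ supported near $r=1$, $\|g\|_j$ is equivalent to the $H^j(\R^2)$ norm in $(X,Z)$. We also need the local norms
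\[
\|g\|_{\varsigma,x_0}^2=k^3\sum_{|I|\le3}\int e^{-2\varsigma\langle k(x-x_0)\rangle}|\td^Ig|^2dx,\qquad\|g\|_{(\varsigma)}=\sup_{x_0}\|g\|_{\varsigma,x_0},\qquad0<\varsigma\le1 .
\]
They satisfy $|g|_1\le C\|g\|_{(1)}\le C\|g\|_{(\varsigma)}\le C\varsigma^{-3/2}\|g\|_{(1)}$. In an energy estimate the weight adds at most $C\varsigma k$ to the growth rate.

\subsection{Computational Lemmas}
The first lemma provides the shear profile. Let $\kappa=0.85$. For a profile $f(Z)$, define a bounded operator on $\cH=H^7(\R)\times H^8(\R)\times H^8(\R)^2$ by
\[
\cL(\omega,\theta,y)=-i\kappa\,(f\omega+f''\phi,\ f\theta+f'\phi,\ fy),\qquad\phi=(\kappa^2-\partial_Z^2)^{-1}\omega .
\]

\begin{Lemma}[\textbf{Rayleigh instability}]\label{ray}
There is a real function $f$, the convolution of a Gaussian with a compactly supported Lipschitz function, with $|f'|\le1$ and the following properties. There are $\beta\in(0.26,0.27)$, $\beta'>0$, an $\cL$-invariant splitting $\cH=\cH_+\oplus\cH_-$ with $0<\dim\cH_+<\infty$, and an equivalent Hilbert norm, such that
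\[
\re\langle\cL Y,Y\rangle\ge(\beta+\beta')|Y|^2\ \text{ on }\cH_+,\qquad\re\langle\cL Y,Y\rangle\le(\beta-\beta')|Y|^2\ \text{ on }\cH_- .
\]
For some $R_0$, one has $|Y|\le C\|\phi\|_{L^2(|Z|\le R_0)}$ on $\cH_+$.
\end{Lemma}

The inequality $2\beta>0.52>\frac12\|f'\|_{L^\infty}$ will allow us to close the nonlinear terms by an energy estimate.

The second lemma solves the equations from $t=-\infty$. A function is of \emph{class $j$} if
\[
g(t,x)=\int e^{\tau t+i\xi\cdot x_h+i\zeta Z}\,\hat g(\tau,\xi,\zeta)\,d\im\tau\,d\xi\,d\zeta,\qquad\re\tau=j\lambda_1 .
\]
Define $|\hat g|_*=\int\|\hat g\|_{(L^1\cap L^\infty)_\zeta(L^2_\xi)}\,d\im\tau$ and the weights
\[
\m=\delta^{-1}+|\tau|+|\xi|+|\zeta|,\qquad\n=k+|\tau|+\bigl||\xi|-\kappa k\bigr|+|\zeta| .
\]
Put $[g]_{\m,\rr}=|\m^3e^{\rr\m}\hat g|_*$, and define $[g]_{\n,\rr}$ likewise.

\begin{Lemma}[\textbf{Analytic solutions}]\label{ana}
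Let $F,G$ be real, axisymmetric and of class $1$, with $[F]_{\m,\delta}\le Ca\delta^{-3}$ and $[G]_{\n,\delta}<\infty$.

{\rm(a)} The equation $L_0w+N(w,w)=F$ has a real axisymmetric solution on $t\le1$. For each fixed $j$ it satisfies $\|w\|_{H^j}\le k^je^{\lambda_1t}$ and
\begin{equation}\label{wbd}
|w|_j+|\partial_tw|_j+|\nabla_hw|_j+k|w_\sigma|_j+k|\nabla_hw_\sigma|_j+k|w_3|_j\le a\delta^{-C}e^{\lambda_1t}.
\end{equation}

{\rm(b)} The linearized equation
\begin{equation}\label{lin}
L_0v+N(w,v)+N(v,w)=G
\end{equation}
has a real axisymmetric solution $v=\sum_{j\ge1}v^{(j)}$ on $t\le1$. It depends linearly on $G$, the term $v^{(j)}$ is of class $j$, and
\[
\sum_je^{j\lambda_1}\bigl|e^{\delta(\n-k)/2}\hat v^{(j)}\bigr|_*\le e^{-\delta k+2n_1}[G]_{\n,\delta}.
\]
\end{Lemma}

The last lemma converts a crude analytic bound into a bound on the time frequency.

\begin{Lemma}[\textbf{Local Bernstein inequality}]\label{bern}
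Let $g$ be holomorphic near $\{|t|\le\rr\}$, with values in a Banach space. Let $N_0,M_0\ge0$, and assume that $\|g\|\le e^{N_0}$ on this disc and $\|g(t)\|\le e^{M_0|t|}$ for real $t$. If $K\ge(N_0+2)/\rr$ and $K\ge M_0\log(e\rr K)$, then $\|g'(0)\|\le CK$.
\end{Lemma}

\section{Formation of a Thin Shear Layer}
Let $T'=T+2\log k$ and $\mathfrak g(t)=\exp(t-e^t)$, so that $\int\mathfrak g=1$. We seed the layer by a horizontal force which is switched off before time $-T$:
\[
F=a\,e^{\lambda t}\mathfrak g(t+T')\,f(Z)\,\mathbf g(x_h),\qquad\mathbf g=e^{(1-r^2)/2}(x_h+x_h^\perp).
\]
The Laplace transform of its time factor is $e^{(\tau-\lambda)T'}\Gamma(1+\lambda-\tau)$, and $(\lambda_1-\lambda)T'=o(1)$. Hence $[F]_{\m,\delta}\le Ca\delta^{-3}$. Let $w$ be given by Lemma \ref{ana}(a) and put $W^0=W^c+w$.

\begin{Proposition}[\textbf{Structure of the layer}]\label{layer}
For $j\le s+40$ the following hold.

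{\rm(i)} $|w(t)|_j\le C_sae^{\lambda t}$ for $t\le1$.

{\rm(ii)} For $t_0\le t\le0$, one has $|w_y|_j=o(a)$ and $|w_{u_h}-ae^{\lambda t}f(Z)\by|_j=o(a)$. The field $\by(t,x_h)$ satisfies $|\by|\le2$, $|\nabla_h\by|_j\le\delta^{-C}$ and $|\by_r|\le1+o(1)$. Moreover, $(\by_r,\by_\theta)=(1,1)+o(1)$ for $|r-1|\le\delta^{1/5}$, and $\by=o(1)$ for $|r-1|\ge1/4$.

{\rm(iii)} For $t_0\le t\le0$, $|w|\le C/k$ outside $\{r\le2,\ |Z|\le\log k\}$.

{\rm(iv)} $\|w(-T)\|_{H^s}\le1/k$, and $\|F(t)\|_{H^{s+2}}\le e^{-k}$ for $t\ge-T$.
\end{Proposition}

\begin{proof}
Part (iv) follows from Lemma \ref{ana}(a), since $e^{-\lambda T}=k^{-s-10}$ and $\mathfrak g(2\log k)=k^2e^{-k^2}$.

Let $w^\sharp=(w_{u_h},w_y)$, and let $B^\sharp$ be the corresponding block of $\nu\cR+B$. It satisfies the first inequality in \eqref{B}. By \eqref{wbd},
\begin{equation}\label{ode}
(\partial_t+w_u\cdot\nabla)w^\sharp+B^\sharp w^\sharp=F+O(a\delta^{-C}e^{\lambda_1t})\bigl(|w^\sharp|+k^{-1}\bigr).
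\end{equation}
Since $w=O(e^{\lambda_1t})$ and $\lambda_1>\lambda+C\delta^2$, this equation can be integrated from $t=-\infty$.

Let $\by^\sharp$ be the solution from $t=-\infty$ of $\partial_t\by^\sharp+B^\sharp\by^\sharp=e^{\lambda t}\mathfrak g(t+T')\mathbf g$. Because $\delta^2T'=o(1)$, one has $|\by^\sharp|_j\le C_se^{\lambda t}$, and horizontal derivatives cost powers of $\delta^{-1}$ at most. By \eqref{wbd}, $w_u\cdot\nabla w^\sharp=O(a^2\delta^{-C}e^{\lambda_1t})$. Thus \eqref{ode} gives $|w^\sharp-af\by^\sharp|_0\le a^2\delta^{-C}e^{\lambda_1t}$. Interpolating with \eqref{wbd} at order $2j$, one obtains
\[
|w^\sharp-af\by^\sharp|_j\le a^{3/2}\delta^{-C}e^{\lambda_1t}.
\]
This proves (i).

For (ii), let $\by$ be the velocity part of $e^{-\lambda t}\by^\sharp$. The coupling between the velocity and $y$ is $O(\delta^2)$. Hence the $y$-part of $e^{-\lambda t}\by^\sharp$ is $o(1)$, and
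\[
\begin{pmatrix}\by_r\\\by_\theta\end{pmatrix}=re^{(1-r^2)/2}\int_{-\infty}^te^{(t-t')(\mathbf N(r)-\lambda)}\,\mathfrak g(t'+T')\,dt'\begin{pmatrix}1\\1\end{pmatrix}+o(1).
\]
If $|r-1|\ge(\lambda T)^{-1/4}$, then $(\lambda-2r^4\Omega)T\to\infty$ and $\by=o(1)$. Otherwise $\mathbf N(r)$ has eigenvectors $(1,\pm1)+o(1)$ and real eigenvalues of modulus at most $\lambda$, so $|\by_r|,|\by_\theta|\le1+o(1)$. For $|r-1|\le\delta^{1/5}$ the positive eigenvalue is $\lambda+o(1/T)$. This proves (ii).

For (iii), integrate \eqref{ode} along the trajectories of $w_u$. By \eqref{wbd}, these move by $o(1)$ in both $x_h$ and $Z$, and the error term contributes $O(1/k)$. If $|Z|\ge\log k$, the force also contributes $O(1/k)$, since $f$ has Gaussian tails. If $r\ge2$, the growth rate along the trajectory is at most $\lambda/2$, and the force contributes $O(e^{-\lambda T/2})=O(1/k)$.
\end{proof}

By (i), \eqref{wbd} and the standard energy estimate, equation \eqref{lin} has in the norms $\|\cdot\|_j$, $j\le s+30$, and in both time directions, a growth rate at most
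\begin{equation}\label{crude}
C_s(1+he^{\lambda t}).
\end{equation}
The forward rate in $L^2$ is at most $\lambda+C\delta^2+Che^{\lambda t}$. The solution in Lemma \ref{ana}(b), being $O(e^{\lambda_1t})$, is therefore given by Duhamel's formula from $t=-\infty$.

\section{Kelvin--Helmholtz Instability of the Layer}

\subsection{Linear Waves}
We need a solution of \eqref{lin} which grows through about $n$ e-foldings and occupies a large part of the layer.

\begin{Proposition}\label{KH}
There is a real axisymmetric solution $v$ of \eqref{lin}, with $|G(t)|_3\le e^{-n}$ for $t\ge t_1$, such that
\begin{gather}
|v(t)|_5\le\delta^{-1}e^{-\beta(n-H(t))}\quad(t_1\le t\le0),\qquad\|v(t_1)\|_{H^s}\le e^{-n/5},\label{vup}\\
\iint_{|r-1|\le1/2,\ |Z|\le R_0}v_3(0)^2\,dX\,dZ\ge\delta ak.\label{vlow}
\end{gather}
\end{Proposition}

\begin{proof}
Put $M_1=h\delta^{-2}$, $M=h\delta^{-3}$ and $K=a^{1/4}k$. Then $n\ll M_1\ll M\ll n_1\ll\delta K$.

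\smallskip
{\bf Initial wave packets.} Let $\Pi_\pm$ be the projections onto $\cH_\pm$, and fix a small $\epsilon_1>0$. Choose $Y^0=(\omega^0,\theta^0,y^0)\ne0$ with Fourier transform in $C_c^\infty$ and $|\Pi_-Y^0|\le\frac12\epsilon_1|\Pi_+Y^0|$. Fix a real nonzero $g_0\in C_c^\infty(0,1)$. Let $g(X)$ be a real linear combination of the functions $g_0(aX-i)$, $0\le i<N_1=\lfloor\delta^{1/4}h\rfloor$, and put $E=\|g\|_{L^2}$. With $\phi^0=(\kappa^2-\partial_Z^2)^{-1}\omega^0$ and $\Phi^0=\re(ge^{i\kappa X}\phi^0)$, define
\[
v^\flat_\sigma=0,\qquad(v^\flat_r,v^\flat_3)=r^{-1}(-\partial_Z\Phi^0,\partial_X\Phi^0),\qquad(v^\flat_\theta,v^\flat_y)=\re\bigl(ge^{i\kappa X}(\theta^0,y^0)\bigr).
\]
Let $\mathfrak p(\xi)$ be the convolution of the indicator of $\{||\xi|-\kappa k|\le n_1\}$ with $(2\pi n_1)^{-1}e^{-|\xi|^2/(2n_1)}$, and put $v_0=\mathfrak p(D_h)v^\flat$. Since $\|(|D_h|-\kappa k)v^\flat\|_j\le ChE$ and $h\ll n_1$,
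\[
\cA v_0=0,\qquad\|v_0-v^\flat\|_j=o(E),\qquad C^{-1}E\le\|v_0\|_j\le CE .
\]

Let $\mathbf k$ be the function with Fourier transform $e^{1-\cosh\omega}$. Then $\int\mathbf k=1$ and, by a contour shift, $|\mathbf k(t)|\le Ce^{-|t|}$. Take
\[
G=M\mathbf k(M(t-t_0))\,v_0 .
\]
The double exponential decay of $\hat{\mathbf k}$ and the Gaussian tails of $\mathfrak p$ give $[G]_{\n,\delta}\le e^{\delta k+Cn_1}E$. Let $v$ be the solution from Lemma \ref{ana}(b).

\smallskip
{\bf Localization in frequency.} Let $\Psi=M_1(1-e^{-(r^2-1)^2})$. We treat two cases together:
\[
(U,E_U,j)=(v,E,8)\qquad\text{or}\qquad(U,E_U,j)=(e^\Psi v,\ E+\|e^\Psi v_0\|_0,\ 0).
\]
The Fourier transform of $e^\Psi$ is a measure whose mass with weight $e^{|\xi|}$ is at most $e^{CM_1}$. Lemma \ref{ana}(b) therefore has two consequences for $t_0\le t\le0$. First, the part of $U(t)$ with frequencies in
\begin{equation}\label{band}
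\bigl||\xi|-\kappa k\bigr|+|\zeta|\ge K
\end{equation}
is bounded, in every fixed Sobolev norm, by $e^{Cn_1-\delta K/4}E\le E$. Second, $U$ is holomorphic on the disc of radius $\delta/4$ about $t$, with $\|U\|_j\le e^{Cn_1}E$ there.

The weight $e^\Psi$ adds at most $CM_1$ to \eqref{crude}, and the source has time integral $O(E_U)$. Hence, for real $t'$ in the disc,
\[
\|U(t')\|_j\le Ce^{CM_1|t-t'|}\bigl(\|U(t)\|_j+E_U\bigr).
\]
Lemma \ref{bern} and the bound on the frequencies \eqref{band} now give
\begin{equation}\label{slow}
\|\partial_tU\|_j+\|(|D_h|-\kappa k)U\|_j+\|\partial_ZU\|_j\le CK(\|U\|_j+E_U).
\end{equation}
Solve the $u$- and $\sigma$-equations of \eqref{lin} for $\nabla U_\sigma$ and $\dv U_u$. By \eqref{slow} and \eqref{wbd}, all remaining terms are $O(K)(\|U\|_j+E_U)$. Since $\kappa k\|U_\sigma\|_j\le C\|\nabla_hU_\sigma\|_j+\|(|D_h|-\kappa k)U_\sigma\|_j$, it follows that
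\begin{equation}\label{slave}
\|U_\sigma\|_j+k^{-1}\|\nabla U_\sigma\|_j+k^{-1}\|\dv U_u\|_j\le Ca^{1/4}(\|U\|_j+E_U).
\end{equation}

\smallskip
{\bf Localization in position.} Take $U=e^\Psi v$. By \eqref{flux} and $u^c\cdot\nabla\Psi=0$, the weight contributes at most $CM_1(\|U_\sigma\|_0+a\|U\|_0)$ to the time derivative of the energy norm. By \eqref{slave} this is $o(h)(\|U\|_0+E_U)$. Also $\|U(t_0)\|_0\le CE_U$, because $M\gg M_1$. Gronwall's inequality gives $\|U(t)\|_0\le e^{Cn}E_U$ on $[t_0,0]$.

The kernel of $\mathfrak p(D_h)$ is bounded by $Ck^2e^{-n_1|x_h|^2/2}$, and $v^\flat$ is supported in $|r-1|\le\delta^{1/4}$. Hence $E_U\le\exp(CM_1\delta^{1/2})E$. On the other hand, $\Psi\ge C^{-1}M_1\delta^{2/5}$ for $|r-1|\ge\frac12\delta^{1/5}$.

Let $\chi(r)$ be a cutoff equal to $1$ for $|r-1|\le\frac12\delta^{1/5}$ and supported in $|r-1|\le\delta^{1/5}$. We have shown $\|(1-\chi)v\|_0\le\exp(-C^{-1}M_1\delta^{2/5})E$. Interpolation with the bound $\|v\|_{20}\le e^{Cn}E$ from \eqref{crude} yields
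\begin{equation}\label{tail}
\|(1-\chi)v(t)\|_{10}\le e^{-n}E,\qquad t_0\le t\le0 .
\end{equation}

\smallskip
{\bf Exponential growth.} Let $\M=\|v\|_8+E$ and $t_0'=t_0+2M^{-1}\log k$. Regard the cylindrical components of $\tilde v=\chi v$ as functions of $(X,Z)\in\R^2$. For $t_0'\le t\le0$, Proposition \ref{layer}(ii), \eqref{wbd}, \eqref{slow} and \eqref{slave} give
\begin{align*}
\partial_t\tilde v_r+he^{\lambda t}(f\partial_X\tilde v_r+f'\tilde v_3)+k\partial_X\tilde v_\sigma&\simeq0,&
\partial_t\tilde v_\theta+he^{\lambda t}(f\partial_X\tilde v_\theta+f'\tilde v_3)&\simeq0,\\
\partial_t\tilde v_3+he^{\lambda t}f\partial_X\tilde v_3+k\partial_Z\tilde v_\sigma&\simeq0,&
\partial_t\tilde v_y+he^{\lambda t}f\partial_X\tilde v_y&\simeq0,
\end{align*}
where $\simeq$ means equality up to $o(h)\M$ in $H^8(\R^2)$. No derivative is lost here. Indeed, $\|\partial_X\tilde v\|_8\le C\M$, the term $w_3\partial_zv$ is $O(a\delta^{-C}K)\M$, and the terms containing $\nabla v_\sigma$ or $\dv v_u$ with coefficient $O(a)$ are $O(aK)\M$. The source is $O(Mk^{-2})E$.

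By \eqref{slave} and the bound on the frequencies \eqref{band}, $\partial_X\tilde v_r+\partial_Z\tilde v_3$ and $(\partial_X^2+\kappa^2)\tilde v$ are $o(1)\M$ in $H^8$. Let $P_+$ be the projection onto positive $X$-frequencies. Put
\[
\omega=\partial_Z\tilde v_r-\partial_X\tilde v_3,\qquad Y=P_+(\omega,\tilde v_\theta,\tilde v_y)\in L^2(\R_X;\cH).
\]
Up to errors $o(1)\M$ in $H^8$, one has $\partial_XP_+\tilde v=i\kappa P_+\tilde v$ and $P_+\tilde v_3=i\kappa(\kappa^2-\partial_Z^2)^{-1}P_+\omega$. Take the curl of the equations for $(\tilde v_r,\tilde v_3)$, and use \eqref{slave} and \eqref{tail}. This gives
\begin{equation}\label{red}
\partial_tY=he^{\lambda t}\cL Y+o(h)\M,\qquad\M\le C(\|Y\|+E).
\end{equation}

Since $\cA v_0=0$, the spatial part of \eqref{lin} maps $v_0$ to $O(h)E$. Duhamel's formula and \eqref{crude} then give $\|v(t_0')-v_0\|_8\le C(hM^{-1}\log k)E=o(E)$. Thus $Y(t_0')=\frac12ge^{i\kappa X}Y^0+o(E)$.

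Put $Y_\pm=\|\Pi_\pm Y\|$. At $t_0'$ one has $Y_-<\epsilon_1Y_+$ and $Y_+\ge C^{-1}E$. As long as these inequalities hold, \eqref{red} and Lemma \ref{ray} give
\[
Y_+'\ge\beta he^{\lambda t}Y_+,\qquad Y_-'\le(\beta-\beta')he^{\lambda t}Y_-+o(h)Y_+ .
\]
So they persist up to $t=0$. If $\epsilon_1$ was chosen small enough, the last assertion of Lemma \ref{ray} gives $Y_+(0)\le C\tn v$, where $\tn v^2=\iint_{|Z|\le R_0}\tilde v_3(0)^2\,dX\,dZ$. Therefore
\begin{equation}\label{grow}
\|v(t)\|_8+|v(t)|_6+E\le Ce^{-\beta(n-H(t))}\tn v,\qquad t_1\le t\le0 .
\end{equation}
For $|v|_6$ we used the two-dimensional Sobolev inequality for $\chi v$, and \eqref{tail} for the rest.

\smallskip
{\bf Superposition.} The solutions $v$ form a real space of dimension $N_1$, on which $\tn\cdot$ is a Hilbert norm. Take an orthonormal basis $v^i$ and let $v=\sum\pm v^i$ with independent random signs. Then $\tn v^2=N_1$, which gives \eqref{vlow}.

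For $t\ge t_1$ the source is $O(Me^{-M/\lambda})E$, which gives the bound on $G$. Let $\ell v$ be one of the functions $e^{\beta(n-H)}\td^Iv$, $|I|\le5$, or a first derivative of one of them in the variables $(kt,kx)$. Inequality \eqref{grow} and equation \eqref{lin} bound the operator norm of the evaluation map $v\mapsto\ell v(t,x)$. This means that $\sum_i|\ell v^i(t,x)|^2\le C$. They also give $\sum_i\|\ell v^i(t)\|_0^2\le CN_1$. By Khintchine's inequality, for fixed $\mathsf p\ge2$,
\[
\mathbb E\int_{t_1}^0\!\!\int|\ell v|^{\mathsf p}\,k^4\,dx\,dt\le C_{\mathsf p}N_1k^2\lambda^{-1}\le k^4 .
\]
Fix $\mathsf p>4$ with $k^{4/\mathsf p}\le\delta^{-1/2}$. For some choice of signs, Morrey's inequality in $(kt,kx)$ gives the first bound in \eqref{vup}.

Finally, \eqref{crude} and \eqref{grow} give
\[
\|v(t_1)\|_{H^s}\le\exp\bigl(C_sH(t_1)-\beta n+o(n)\bigr).
\]
Since $H(t_1)=e^{1-\Lambda}n$, the second bound in \eqref{vup} holds if $\Lambda$ is large.
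\end{proof}

\subsection{Nonlinear Waves}
We now pass to an exact solution of the unforced system.

\begin{Proposition}\label{exact}
There is a smooth solution $W$ of \eqref{P} on $[-T,0]\times\R^3$, with $|W-W^c|\le Ca$ and $\|W(-T)-W^c\|_{H^s}\le2/k$, such that
\[
W=W^0+a^5v+e,\qquad\|e(t)\|_{(1)}\le a^7e^{-2\beta(n-H(t))}\qquad(t_1\le t\le0).
\]
\end{Proposition}

\begin{proof}
Let $W^a=W^0+a^5v$, and let $W$ be the axisymmetric solution with $W(t_1)=W^a(t_1)$.

\smallskip
{\bf Backward estimate.} On $[-T,t_1]$, the difference $W-W^0$ has the growth rate \eqref{crude} in $\|\cdot\|_s$ as long as it is $O(1/k)$. By \eqref{vup} and Proposition \ref{layer}(iv),
\[
\|W-W^0\|_{H^s}\le k^Ce^{C_s(H(t_1)+T)}\bigl(e^{-n/5}+e^{-k}\bigr)\le e^{-n/10}
\]
for large $\Lambda$. This closes the estimate and gives the bound at $t=-T$.

\smallskip
{\bf Forward estimate.} Take $\varsigma=\delta a$. On $[t_1,0]$ the residual $\mathcal P(W^a)=F+a^5G+a^{10}N(v,v)$ satisfies
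\begin{equation}\label{res}
\|\mathcal P(W^a)\|_{(\varsigma)}\le C\varsigma^{-3/2}a^{10}k\delta^{-2}e^{-2\beta(n-H(t))}.
\end{equation}
Assume $\|e\|_{(\varsigma)}\le a^7$. By Proposition \ref{layer} and \eqref{wbd}, $\nabla W^a$ equals $\partial_zw_{u_h}$ up to $o(h)$ in $|\cdot|_3$. Write \eqref{P} as $\partial_tW+\sum A_j(W)\partial_jW=O(W)$. For $|I|\le3$, the functions $e^I=\td^Ie$ then satisfy
\begin{equation}\label{eI}
\Bigl(\partial_t+\sum_jA_j(W)\partial_j\Bigr)e^I=-e^I_3\,\partial_zw_{u_h}+\sum_{|I'|\le|I|,\ I'_3<I_3}O(h)e^{I'}-\td^I\mathcal P(W^a)+\cdots .
\end{equation}
The omitted terms are $o(h)\|e\|_{\varsigma,x_0}$ in the weighted $L^2$ norm. The terms arising from the derivatives of $S$ and of the weight are also of this size.

The swirl is given a small weight as follows. Let $\chi_1(r)\in[0,1]$ equal $1$ for $|r-1|\le1/4$ and vanish for $|r-1|\ge1/2$. Axisymmetry gives $D_tu_\theta+u_ru_\theta/r=0$. Hence $\td^I(\chi_1e_\theta)$ solves a transport equation whose right side is, up to terms of the omitted type, $\chi_1$ times the $\theta$-component of that of \eqref{eI}. For fixed $0<\epsilon_3\ll\epsilon_2\ll1$ put
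\[
\mathcal N^2=k^3\sum_{|I|\le3}\epsilon_3^{2I_3}\int e^{-2\varsigma\langle k(x-x_0)\rangle}\Bigl(\langle Se^I,e^I\rangle-(1-\epsilon_2^2)|\td^I(\chi_1e_\theta)|^2\Bigr)dx .
\]
Then $\mathcal N$ is equivalent to $\|e\|_{\varsigma,x_0}$. Where $\chi_1\ne1$ one has $\partial_zw=o(h)$. Where $\chi_1=1$, Proposition \ref{layer}(ii) and $|f'|\le1$ bound the contribution of the first term of \eqref{eI} to the integrand of $(\mathcal N^2)'$ by
\[
(2+o(1))he^{\lambda t}|e_3^I|\bigl(|e_r^I|+2\epsilon_2^2|e_\theta^I|\bigr)\le(1+C\epsilon_2)he^{\lambda t}\bigl(|e_3^I|^2+|e_r^I|^2+\epsilon_2^2|e_\theta^I|^2\bigr).
\]
The sum over $I'$ contributes $O(\epsilon_3\epsilon_2^{-2}h)\mathcal N^2$. Therefore
\[
\mathcal N'\le0.51\,he^{\lambda t}\mathcal N+C\|\mathcal P(W^a)\|_{(\varsigma)} .
\]
Since $2\beta>0.52$, \eqref{res} gives $\mathcal N\le Ca^{15/2}\delta^{-7/2}e^{-2\beta(n-H(t))}$, uniformly in $x_0$. This improves the assumption and completes the proof.
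\end{proof}

\section{Sound Emission and Blow-up: Proofs of Theorems \ref{main1} and \ref{main2}}
Let $\chi_0\in C_c^\infty(\R^3)$ equal $1$ on the unit ball and put $W_0=\chi_0(x/(5cT))W(-T)$. Then $W_0\in C_c^\infty$, and by Proposition \ref{exact},
\begin{equation}\label{size}
\|W_0\|_{H^s}\le C\delta T^{1/2}\le C(\delta\log(1/\delta))^{1/2},\qquad\|W_0\|_{L^1}\le C\delta T\le C\log(1/\delta).
\end{equation}

\begin{Proposition}\label{blow}
There is $\eta_0>0$ such that no solution $W'\in C([-T,1];H^3)$ of \eqref{P} with $\rho,e_1,q>0$ satisfies $\|W'(-T)-W_0\|_{H^3}<\eta_0$.
\end{Proposition}

\begin{proof}
Suppose that $W'$ is such a solution, and let $\rho,u,p$ denote its fields. If $\eta_0$ is small, the solution with data $W(-T)+W'(-T)-W_0$ exists up to $t=0$ and stays within $k^{-10}$ of $W$ in $H^3$. Its characteristic speeds are below $2c$, so it coincides with $W'$ for $|x|\le20$, $t\le0$. Set
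\begin{gather*}
t_2=-20h^{-1}\log k,\qquad\tilde t=t-t_2,\qquad t_\sharp=k^{-9/10},\\
R=4k^{-1}\log k,\qquad\eta=k^{-1/2},\qquad L=k^{-1/6},\qquad\mu=a^{30}k .
\end{gather*}
We work on $0\le\tilde t\le t_\sharp$. No bound on the size of $W'$ near the layer is available for $t>0$.

\smallskip
{\bf The source.} By \eqref{vlow}, \eqref{wbd} and Proposition \ref{exact}, the integral of $u_3(0)^2$ over $\{|r-1|\le1/2,\ |Z|\le R_0\}$ is at least $2a^{12}/k$. Since $|\partial_tu_3|\le Ck$, it is at least $a^{12}/k$ for $-a^7/k\le t\le0$. Fix a real nonzero $\psi\in C_c^\infty(\R^2)$ and let $\psi_L=\psi((x_h-x_*)/L)^2$. Averaging over $x_*$, one finds a point with $|x_*|\le2$ such that
\begin{equation}\label{src}
\int_{-a^7/k}^0\int_{|z|\le R}\psi_Lu_3^2\,dx\,dt\ge C^{-1}a^{19}L^2k^{-2}.
\end{equation}

\smallskip
{\bf The quiet region.} By \eqref{vup} and Proposition \ref{exact}, at time $t_2$ the difference $W'-W^0$ is $O(k^{-4})$ in the scaled local $H^3$ norm on $|x|\le20$. By Proposition \ref{layer}(i),(iii) and interpolation, $\td^Iw=O(k^{-3/4})$, $|I|\le3$, outside $\{r\le5/2,\ |z|\le R/2\}$.

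Cut off $W'(t_2)-W^c$ so that it vanishes in this set and for $|x|\ge20$, and is unchanged in $\{|x|\le19\}\setminus\{r<3,\ |z|<R\}$. Add $W^c$, and let $W^q$ be the solution with these data at $t_2$. With $\varsigma=k^{-1/10}$, one has $\|W^q-W^c\|_{(\varsigma)}\le Ck^{-3/5}$ at $t_2$. The growth rate of this norm is $O(\varsigma k)=O(1/t_\sharp)$, so such a bound persists for $\tilde t\le t_\sharp$.

The vertical characteristic speeds of $W^q$ are therefore at most $c+\eta$ in modulus. Local uniqueness gives
\begin{equation}\label{quiet}
|W'-W^c|\le Ck^{-3/5}\quad\text{if }|x|\le10,\text{ and either }r\ge4\text{ or }|z|\ge R+(c+\eta)\tilde t .
\end{equation}
In particular, the fluxes through the boundary of the box $\mathcal B=\{r\le5,\ |z|\le1\}$ are bounded. Conservation of mass and energy gives
\begin{equation}\label{en}
\int_{\mathcal B}\rho(1+|u|^2)\,dx\le C .
\end{equation}
Moreover, every particle in $\{r\le3,\ |z|\le1/4\}$ was in $\mathcal B$ at time $t_2$, because it cannot have crossed the region \eqref{quiet} in time $t_\sharp$.

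\smallskip
{\bf The weighted functional.} Divide $\rho$ and $p$ by the pressure of $W^c$ at $x_*$. This leaves the equations unchanged. Define $m$ by $D_tm=0$ and $m(t_2)=1-p^{1/\gamma}/\rho$, and put $P=\rho(1-m)$. Then $\partial_tP+\dv(Pu)=0$, and \eqref{ent} gives $p\ge e^{-b\tilde t}P^\gamma$.

All integrals below are over $\{x_h\in\operatorname{supp}\psi_L,\ |z|\le R+(c+\eta)\tilde t\}$. There $|m|\le C\delta^2$. On the two moving faces, \eqref{quiet} shows that $P-1$, $p-1$, $u_3$ and $m$ are $O(L)$; the particles on these faces have stayed in the quiet region. Define
\[
\varphi=\psi_Le^{-\mu c\tilde t}\cosh\mu z,\qquad\Phi=\psi_Le^{-\mu c\tilde t}\sinh\mu z,\qquad\varphi_1=\psi_Le^{-\mu c\tilde t}(\cosh\mu z-1).
\]
Since $\mu R$ and $\mu\eta t_\sharp$ are small, one has $\varphi\le C$ and $\int\varphi\le C\cV$, where $\cV=L^2/\mu$. Put $\Pi(P)=P^\gamma-1-\gamma(P-1)\ge0$ and
\[
J_1=\int\varphi(P-1)+\frac1c\int\Phi\rho u_3,\qquad J_2=\int\varphi_1\rho m^2,\qquad\cD=\int\varphi\bigl(\rho u_3^2+\Pi(P)\bigr).
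\]
The conservation laws for $P$, $\rho u_3$ and $\rho m^2$ give
\begin{align*}
J_1'&=\frac\mu c\int\varphi\bigl(\rho u_3^2+p-1-\gamma(P-1)\bigr)-\mu\int\Phi\rho mu_3\\
&\qquad+\int u_h\cdot\Bigl(P\nabla_h\varphi+\frac1c\rho u_3\nabla_h\Phi\Bigr)+O(L^3),\\
J_2'&=-\mu cJ_2+\mu\int\Phi\rho m^2u_3+\int\rho m^2u_h\cdot\nabla_h\varphi_1+O(L^3).
\end{align*}
We estimate three kinds of terms.

First, $P+P^\gamma\le C(1+\Pi)$. Hence $\int\varphi\rho\le C(\cV+\cD)$, and the first integral in $J_1'$ is at least $\cD-Ct_\sharp(\cV+\cD)$.

Second, the horizontal gradients of $\varphi,\Phi,\varphi_1$ are bounded by $CL^{-1}\varphi^{1/2}$. By \eqref{en}, the terms containing $u_h$ are at most
\[
CL^{-1}(\cV+\cD)^{1/2}\le\frac\mu{20c}\cD+Ck^{-1/7}\mu\cV .
\]

Third, $\Phi^2\le2\varphi\varphi_1$ and $4|m|\le1$. The remaining terms in $J_1'-4J_2'$ are therefore at least
\[
4\mu cJ_2-2\mu(2J_2\cD)^{1/2}\ge-\frac\mu{2c}\cD .
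\]
With $\cJ=(J_1-4J_2)/\cV$, we conclude that
\begin{equation}\label{ineq}
\cJ'\ge\frac\mu{3c}\,\frac{\cD}{\cV}-Ck^{-1/7}\mu .
\end{equation}

\smallskip
{\bf The contradiction.} At $t_2$ one has $P=p^{1/\gamma}=1+O(L)$ and $u_3=O(1/k)$. Hence
\[
\cJ(t_2)\ge-CL-C(\mu R)^3\ge-a^{85}.
\]
On $[t_2,0]$ one has $\rho\ge1/2$ and $\mu c\tilde t=o(1)$. Integrating \eqref{ineq} and using \eqref{src}, one obtains
\[
\cJ(0)\ge C^{-1}a^{19}(\mu/k)^2-a^{85}-Ck^{-1/7}\ge a^{80}.
\]
Since $|P-1|\le C(\Pi^{1/2}+\Pi)$, the Cauchy--Schwarz inequality gives
\[
\cJ\le J_1/\cV\le C\bigl((\cD/\cV)^{1/2}+\cD/\cV\bigr).
\]
Thus $\cD/\cV\ge C^{-1}a^{80}\cJ$ whenever $\cJ\ge a^{80}$. Since $k^{-1/7}\ll a^{160}$, \eqref{ineq} yields $\cJ'\ge C^{-1}a^{110}k\cJ$ for $t\ge0$. At $t=t_\sharp/2$ this gives
\[
\cJ\ge a^{80}\exp(C^{-1}a^{110}k^{1/10})=a^{80}\exp(C^{-1}a^{-90}).
\]
But \eqref{en} gives $\cJ\le C/\cV\le Ck^2$. This is a contradiction.
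\end{proof}

\begin{proof}[\textbf{Proof of Theorems \ref{main1} and \ref{main2}}]
Let $V_0$ correspond to $W_0$, and shift time by $T$. The change of unknowns is smooth, so $V_0-\bar V$ satisfies \eqref{size}. By Proposition \ref{blow}, the lifespan is at most $T+1\le C\delta^{-1}\log(1/\delta)$ on an $H^3$-neighborhood of $V_0$.

For Theorem \ref{main2}, take $\nu=1$ and choose $\delta$ so that the first bound in \eqref{size} equals $\epsilon$.

For Theorem \ref{main1}, take $\nu=1/\log(1/\delta)$. If $V$ solves \eqref{sys} with rate $\nu$, then $V(t/\nu,x/\nu)$ solves it with rate $1$. The rescaled data satisfy
\[
\|V_0(\cdot/\nu)-\bar V\|_{H^s}\le C\nu^{1-s}\delta^{1/2},\qquad\|V_0(\cdot/\nu)-\bar V\|_{L^1}\le C\nu^2 .
\]
Both bounds tend to zero with $\delta$, and the scaling maps $H^3$-neighborhoods to $H^3$-neighborhoods.
\end{proof}

\section{Appendix: Proofs of the Computational Lemmas}

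\subsection{Proof of Lemma \ref{ray}}
A solution of Rayleigh's equation $(f-\mathsf c)(\phi''-\kappa^2\phi)=f''\phi$ which decays at infinity, with $\im\mathsf c>0$, gives the eigenvalue $-i\kappa\mathsf c$ of $\cL$. For a piecewise linear profile with kinks at $Z_i$ and slope jumps $\Delta_i$, the numbers $\kappa\mathsf c$ are the eigenvalues of the matrix
\[
\kappa f(Z_i)\delta_{ij}+\tfrac12\Delta_ie^{-\kappa|Z_i-Z_j|}.
\]
Take the odd profile equal to $Z$ on $[0,1]$, to $2-Z$ on $[1,5/2]$, and to $-1/2$ beyond. Separating even and odd vectors, one finds that the numbers $-(\kappa\mathsf c)^2$ are the eigenvalues of $-(\mathbf P-\mathbf Q)(\mathbf P+\mathbf Q)$, where
\[
\mathbf P=\begin{pmatrix}\kappa-1&-e^{-3\kappa/2}\\\frac12e^{-3\kappa/2}&\frac12(1-\kappa)\end{pmatrix},\qquad
\mathbf Q=\begin{pmatrix}-e^{-2\kappa}&-e^{-7\kappa/2}\\\frac12e^{-7\kappa/2}&\frac12e^{-5\kappa}\end{pmatrix}.
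\]
For $\kappa=0.85$,
\[
-(\mathbf P-\mathbf Q)(\mathbf P+\mathbf Q)=\begin{pmatrix}0.0486\ldots&0.0295\ldots\\0.0267\ldots&0.0321\ldots\end{pmatrix}.
\]
This positive matrix multiplies each entry of $(7,5)^t$ by more than $0.068>0.26^2$. By the Perron--Frobenius theorem there is a root with $\kappa\im\mathsf c>0.26$.

Bring the profile linearly to zero on $\ell\le|Z|\le2\ell$. The new slope jumps are $O(1/\ell)$, so the root persists for large $\ell$. Then convolve with a narrow Gaussian. As its width tends to zero, the potentials $f''/(f-\mathsf c)$ converge weakly as measures, with bounded variation and Gaussian tails. The Jost function, defined by the usual Volterra equation, converges locally uniformly in $\im\mathsf c>0$. By Hurwitz's theorem the root persists again. Both operations preserve $|f'|\le1$.

The operator $\cL$ is a compact perturbation of multiplication by $-i\kappa f$. Its spectrum in the right half-plane therefore consists of isolated eigenvalues of finite multiplicity. Choose $\beta\in(0.26,0.27)$ below the real part of the eigenvalue just found, with no spectrum on the line $\re=\beta$. The Riesz projections and the associated Lyapunov norms give the splitting.

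The subspace $\{\omega=0\}$ is invariant and carries only imaginary spectrum, so it meets $\cH_+$ trivially. Hence $Y\mapsto\phi$ is injective on the finite-dimensional space $\cH_+$. This gives the last assertion. \qed

\subsection{Proof of Lemma \ref{ana}}
Let $\varpi=\m^pe^{\rr\m}$, with $p\le4$ and $\rr\le\delta$. Then $|\nabla_\xi\log\varpi|\le5\delta$. By \eqref{B}, conjugation by $\varpi$ changes $B$ by an operator of norm $O(\delta^2)$ on $L^2_\xi$. For $\Sigma$ of class $j$, the energy identity therefore gives a unique solution $w=L_0^{-1}\Sigma$ of class $j$. For each $(\tau,\zeta)$ it satisfies
\[
\|\varpi\hat w\|_{L^2_\xi}\le\frac{\|\varpi\hat\Sigma\|_{L^2_\xi}}{j\lambda_1-\lambda-C\delta^2}\le\frac{C}{j\delta^{3/2}}\|\varpi\hat\Sigma\|_{L^2_\xi}.
\]
By uniqueness, $L_0^{-1}$ preserves reality and axisymmetry. For $p\le3$, the equations for $w_\sigma$ and $w_3$ give
\[
\langle k\zeta\rangle\|\varpi(\hat w_\sigma,\hat w_3)\|_{L^2_\xi}\le C\|\varpi\m\hat w\|_{L^2_\xi}+C\|\varpi\hat\Sigma\|_{L^2_\xi}.
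\]
Also $\int k\langle k\zeta\rangle^{-1}|g|\,d\zeta\le C\log k\,\|g\|_{L^1\cap L^\infty}$. Hence each of the functions
\[
g=w,\quad\nabla_hw,\quad\partial_Zw,\quad\partial_zw_\sigma,\quad\dv w_u,\quad kw_3,\quad kw_\sigma
\]
satisfies
\begin{equation}\label{fac}
|\varpi\hat g|_*\le\delta^{-2}|\varpi(1+\m/j)\hat\Sigma|_* ,
\end{equation}
where for the last two only the $L^1_\zeta$ norm is taken on the left. The same holds with $\n$ in place of $\m$, since $|\xi|\le C\n$.

Every term of $N$ is a product of two such functions. The factor $kw_3$ occurs only in $w_3\partial_zw'=(kw_3)\partial_Zw'$, so Young's inequality applies in $\zeta$. The weight $\m$ is subadditive, and $\|\hat g\|_{L^1_\xi}\le C\|\m^2\hat g\|_{L^2_\xi}$. Apply \eqref{fac} with $p=3$ to one factor and with $p=2$ to the other. Put $\rr_i=\rr+(\delta-\rr)/(i+1)$, so that $\m e^{\rr\m}\le(i+1)(\delta-\rr)^{-1}e^{\rr_i\m}$. For $\Sigma_i,\Sigma_l$ of classes $i,l$ and $0<\rr<\delta$, one obtains
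\begin{equation}\label{prod}
[N(L_0^{-1}\Sigma_i,L_0^{-1}\Sigma_l)]_{\m,\rr}\le\frac{\delta^{-C}}{\delta-\rr}\bigl([\Sigma_i]_{\m,\rr_i}[\Sigma_l]_{\m,\rr}+[\Sigma_i]_{\m,\rr}[\Sigma_l]_{\m,\rr_l}\bigr).
\end{equation}
The weight $\n$ of a sum of frequencies is at most $\m$ of one plus $\n$ of the other. So \eqref{prod} also holds with $\n$ on the left and on either one of the two sources.

Define $\Sigma_1=F$, $\Sigma_1'=G$, $w^{(j)}=L_0^{-1}\Sigma_j$, $v^{(j)}=L_0^{-1}\Sigma_j'$ and
\[
\Sigma_j=-\sum_{i+l=j}N(w^{(i)},w^{(l)}),\qquad\Sigma_j'=-\sum_{i+l=j}\bigl(N(w^{(i)},v^{(l)})+N(v^{(l)},w^{(i)})\bigr).
\]
One has $(\delta-\rr_i)^{1-i}\le e(\delta-\rr)^{1-i}$ and $\sum_{i+l=j}i^{-2}l^{-2}\le Cj^{-2}$. Induction with \eqref{prod} gives, for a fixed exponent $C'$ and all $\rr<\delta$,
\[
[\Sigma_j]_{\m,\rr}\le\frac{[F]_{\m,\delta}}{j^2}\Bigl(\frac{a\delta^{-C'}}{\delta-\rr}\Bigr)^{j-1},\qquad
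[\Sigma_j']_{\n,\rr}\le\frac{[G]_{\n,\delta}}{j^2}\Bigl(\frac{a\delta^{-C'}}{\delta-\rr}\Bigr)^{j-1}.
\]
For (a), take $\rr=\delta/2$ and sum, using \eqref{fac}. Each further derivative in $(t,x_h,Z)$ costs a factor $O(\delta^{-1})$. For (b), take $\rr=\delta-a^{1/2}$. The ratio of the series is then $a^{1/2}\delta^{-C'}=o(1)$, and $e^{\rr\n}\ge e^{\delta k-n_1}e^{\delta(\n-k)/2}$. \qed

\subsection{Proof of Lemma \ref{bern}}
The function $\log\|g\|$ is subharmonic. In the upper half-disc, $\re t+\frac2\pi\im(t\log(\rr/t))$ is harmonic, equals $|t|$ on the diameter, and is nonnegative on the arc. The harmonic measure of the arc is $O(|t|/\rr)$ for $|t|\le\rr/2$. The lower half-disc is treated in the same way. The maximum principle gives
\[
\log\|g(t)\|\le C|t|\bigl(N_0/\rr+M_0\log(e\rr/|t|)\bigr),\qquad|t|\le\rr/2 .
\]
The right side is bounded on $|t|=1/K$, and Cauchy's estimate completes the proof. \qed

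\end{document}
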